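\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\title{Non-resonant periodic points and Zariski dense orbits for cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Gal}{\mathcal{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}
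\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a variety of dimension $k\geq 2$ in characteristic zero, with one dynamical degree larger than all the others. We show that either $f$ preserves a rational geometric structure, or it has a Zariski dense set of periodic points whose multipliers are multiplicatively independent. In the second case we deduce the Zariski dense orbit conjecture for $f$, in particular over $\overline{\Qq}$. The conjecture also follows for birational maps whose only invariant structure is a volume form. For every rational map $f$ of $\P^k$ with a dominant degree, the results apply to $f\circ A$ for all $A$ in a Zariski dense open subset of $\mathrm{Aut}(\P^k)$.

The main tool is a density theorem for monodromies along periodic orbits in positive characteristic, which we apply to the derivative of $f$ modulo $p^2$.
\end{abstract}

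\section{Introduction}

Let $X$ be a variety of dimension $k\geq 2$ over an algebraically closed field $K$, and let $f$ be a dominant rational self-map of $X$. Given an ample divisor $H$ on a projective model, the degrees and the dynamical degrees of $f$ are
$$\lambda_l(f):=(f^*H)^l\cdot H^{k-l},\qquad d_l:=\lim_{n\to\infty}\lambda_l(f^n)^{1/n}.$$
The map is \emph{cohomologically hyperbolic} if some $d_s$ is larger than all the other $d_l$. By log-concavity, we then have $d_l\neq d_{l+1}$ for all $l$.

Following Guedj \cite{Gu}, one expects such a map to behave like a hyperbolic dynamical system. For maps of $\P^k$, Vigny \cite{Vi} confirmed this after a generic twist: under a hypothesis on the indeterminacy set, $f\circ A$ has a hyperbolic measure of maximal entropy for $A$ outside a pluripolar subset of $\mathrm{Aut}(\P^k)$. See Luo and Zhou \cite{LZ} for recent progress on such measures. Xie \cite{X2} proved that the periodic points of every cohomologically hyperbolic map are Zariski dense, and Li \cite{Li} surveys and extends what is known about their number.

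We are interested here in the \emph{multipliers} $\alpha_1,\dots,\alpha_k$ of these points, that is the eigenvalues of $Df^n$ at a fixed point of $f^n$. A \emph{resonance} is a relation $\alpha_1^{\chi_1}\cdots\alpha_k^{\chi_k}=1$ with $\chi\in\Zz^k\setminus\{0\}$. An invariant volume form or symplectic form forces resonances. Does every periodic point have a resonance only when such a structure is present? There are countably many resonances to avoid and only countably many periodic points to choose from, so a density statement is not enough.

The same difficulty is at the heart of the \emph{Zariski dense orbit conjecture} of Zhang, Amerik--Bogomolov--Rovinsky \cite{ABR} and Medvedev--Scanlon \cite{MS}. It states that, in characteristic zero, a map without non-constant invariant rational function has a Zariski dense orbit in $X(K)$. This is known when $K$ is uncountable \cite{AC}, and the main case is $K=\overline{\Qq}$. It is also known for several special classes, among them endomorphisms of projective surfaces \cite{X1} and, by the growth of heights, birational maps with $d_1>d_3$ \cite{MX} (see also \cite{MW}). It is shown in \cite{ABR} that one periodic point without resonance produces a dense orbit. As far as we know, such points were available only in examples and for sufficiently general members of families.

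We say that $f$ is \emph{structure-free} if it preserves no rational affine connection, and no rational subbundle of the bundle $\End_0(TX)$ of trace-free endomorphisms other than $0$ and $\End_0(TX)$. This excludes invariant foliations, webs and, for $k\geq 4$, symplectic forms. It allows an invariant volume form.

\begin{Theorem}\label{main}
Let $K$ be algebraically closed of characteristic zero, and let $f$ be cohomologically hyperbolic and structure-free.
\begin{enumerate}
\item There is a Zariski dense set of periodic points, with $f$ \'etale along their orbits, whose only possible resonances are of the form $(\alpha_1\cdots\alpha_k)^m=1$.
\item If $f$ preserves no rational connection on the canonical bundle, these points can be chosen with multiplicatively independent multipliers.
\item If $f$ is birational, or if $f$ is as in point 2, then some point of $X(K)$ has a well defined and Zariski dense orbit.
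\end{enumerate}
\end{Theorem}

There is no hypothesis on the dimension, on the index $s$, on the indeterminacy set or on algebraic stability. In the situation of point 3, if $X$ and $f$ are defined over a number field, then rational points are potentially dense in $X$. The hypotheses hold for the twists considered in \cite{Vi}, with an algebraic exceptional set.

\begin{Theorem}\label{twist}
Let $K$ be as above and let $f$ be a dominant rational map of $\P^k$ such that $\lambda_s(f)>\lambda_l(f)$ for some $s$ and all $l\neq s$. For every $A$ in a Zariski dense open subset of $\mathrm{Aut}(\P^k)$, the map $f\circ A$ is cohomologically hyperbolic, is structure-free and preserves no rational connection on the canonical bundle. Hence it has a Zariski dense set of periodic points without resonance, and a Zariski dense orbit.
\end{Theorem}

We do not prove the conjecture for all cohomologically hyperbolic maps. Theorem \ref{main} leaves out the maps which are not structure-free, and point 3 leaves out the non-invertible maps preserving a connection on the canonical bundle.

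\medskip

Here is the plan of the proof. As in \cite{Fak,X2}, we reduce $f$ modulo a prime $p$ and lift periodic points to the ring $W$ of Witt vectors of $\overline{\Ff}_p$. Write $\log\alpha_i\equiv p\ell_i \pmod{p^2}$. If the elements $\ell_i\in\overline{\Ff}_p$ are linearly independent over $\Ff_p$, there is no resonance. So countably many conditions follow from a single Zariski open condition. It concerns the monodromy, along a periodic orbit in characteristic $p$, of a cocycle which records $f$ modulo $p^2$. This is in the spirit of Buium's $p$-jets \cite{Bui} and of the generic elements of Prasad and Rapinchuk \cite{PR}.

We then need periodic orbits with generic monodromy. In characteristic $p$, the solutions of $f^n(x)=x$ may have very large multiplicities and may lie in the indeterminacy set. We therefore count valuations instead of points, using the Hodge index theorem (Section \ref{count}). In Section \ref{density} we show that a relation satisfied by many monodromies would contradict B\'ezout's theorem. This step combines the degree reduction of incidence geometry \cite{GK,W2} with an algebraic form of the comparison principle of Bedford and Taylor \cite{BT}. The cocycle is computed in Section \ref{witt}. This requires that no invariant structure appears modulo $p$, which is the object of Section \ref{bounded}. The last two sections deal with dense orbits and with twists.

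\medskip
\noindent{\bf Notations and preliminaries.}
A \emph{divisor} on a variety $Y$ is a $\Qq$-Cartier divisor on a normal projective model of $Y$, identified with its pull-backs to higher models. A \emph{valuation} is a positive multiple of $\mathrm{ord}_Z$, where $Z$ is a prime divisor of such a model. We view a divisor $D$ as a homogeneous function $v\mapsto D(v)$ on valuations. Maxima of divisors are divisors, and $D_+:=\max(D,0)$ and $D_-:=\max(-D,0)$ have disjoint supports on a suitable model.

A finite set of rational functions $\varphi_i$, not all zero, defines the base point free divisor $v\mapsto-\min_i v(\varphi_i)$. We call its positive rational multiples \emph{free}. Free divisors are nef, and are stable under sums and maxima. We write $D\preceq D'$ when $D'-D$ is pseudo-effective.

We use the following facts, valid in any characteristic. If $\Omega$ is a product of $\dim Y-2$ nef divisors, the form $(D,D')\mapsto D\cdot D'\cdot\Omega$ has at most one positive square (Hodge index theorem). If $D,D_1,\dots,D_k$ are nef on $X$ and $L$ is big and nef, we have Siu's inequalities \cite{Dang}:
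\begin{equation}\label{siu}
D\preceq k\,\frac{D\cdot L^{k-1}}{L^k}\,L,\qquad
D_1\cdots D_k\leq C_k\,\frac{(D_1\cdots D_l\cdot L^{k-l})(L^l\cdot D_{l+1}\cdots D_k)}{L^k}.
\end{equation}
Finally, dynamical degrees are Zariski lower semi-continuous in families over an integral noetherian scheme \cite{X2}.

We take for $X$ the closure in $\P^r$ of an affine variety with coordinates $z_i$, and for $H$ the free divisor of $\{1,z_1,\dots,z_r\}$. We write $x_j:=f^j(x)$ and $H_j:=(f^j)^*H$. The letter $U$ denotes a non-empty smooth affine open subset of $X\cap\Aa^r$ on which $f$ is defined. Then $h$ is the free divisor of a finite generating set of $K[U]$ containing $1$ and the $z_i$, and $h_j:=(f^j)^*h$. We have $H\leq h\preceq CH$, and $h$ measures the proximity to $X\setminus U$.

For two points $x,y$ with values in a valued extension of $K$, the numbers $H(x)$ and $h(x)$ are defined by the same formulas. With $z_0=1$, the valuation of the projective distance is
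$$E(x,y):=\min_{i,j}v\big(z_i(x)z_j(y)-z_j(x)z_i(y)\big)+H(x)+H(y)\geq 0.$$
Let $\varphi\in K[U]$. If $E(x,y)>Ch(x)$, then $v(\varphi(x)-\varphi(y))\geq E(x,y)-Ch(x)$, for a suitable constant $C$. Applying this on $U\cap f^{-1}(U)$ and iterating, we get a constant $C$ independent of $n$ such that, with $\beta=h(x_0)+\dots+h(x_n)$,
\begin{equation}\label{lip}
E(x,y)>C\beta\ \Longrightarrow\ h(y_j)=h(x_j)\ \text{ and }\ E(x_j,y_j)\geq E(x,y)-C\beta\quad (j\leq n).
\end{equation}

In Sections \ref{bounded} to \ref{orbits}, the map $f$ is cohomologically hyperbolic with largest dynamical degree $d_s$. The constants $C>0$ and $0<\theta<1$ may change from line to line.

\section{Invariant structures have bounded degree}\label{bounded}

In this section the characteristic of $K$ is arbitrary. We begin with two consequences of the Hodge index theorem.

\begin{lemma}\label{hodge}
Let $q$ be a real symmetric bilinear form with at most one positive square.
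\begin{enumerate}
\item If all the products of $A,B,A',B'$ are non-negative, then
$$q(A,B)q(A',B')\leq 4\max\big(q(A,A')q(B,B'),\ q(A,B')q(A',B)\big).$$
\item Assume that the products of an element of $\{A,A'\}$ with an element of $\{B,B'\}$ are $O(N)$, that $q(A',B')\asymp N$, and that the products within each pair are $O(\eta N)$. Then
$$q(A,B)q(A',B')-q(A,B')q(A',B)=O(\eta N^2).$$
\end{enumerate}
\end{lemma}
\begin{proof}
By adding four new orthogonal negative directions, we make the four vectors isotropic without changing their mutual products. The first point is then a consequence of Ptolemy's inequality.

For the second point, let $\Delta$ be the left-hand side and $N_0=q(A',B')$. Put $A_1=A-N_0^{-1}q(A,B')A'$ and $B_1=B-N_0^{-1}q(A',B)B'$. For a suitable sign, the Gram matrix of $A'+B'$ and $A_1\pm B_1$ is $\mathrm{diag}(2N_0,2|\Delta|/N_0)+O(\eta N)$. It cannot be positive definite, which gives the bound.
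\end{proof}

The next lemma is in the spirit of \cite{BFJ} and of the recursive inequalities of \cite{X2}.

\begin{lemma}\label{growth}
We have $\lambda_s(f^n)\asymp d_s^n$, and $H_j\preceq C\theta^{\min(j,n-j)}(H_0+H_n)$ for $0\leq j\leq n$. In particular $(h_0+\dots+h_n)^k=O(d_s^n)$ for every $U$.
\end{lemma}
\begin{proof}
The first assertion is clear if $s=k$. Otherwise let
$$\Phi(i,j):=H_0^{k-s-i}H_1^iH_{n+1}^{s-j}H_{n+2}^j.$$
Since $H_1\preceq CH_0$ and $H_0\preceq CH_1$, all these numbers are comparable to $\lambda_s(f^n)$. We apply the second point of Lemma \ref{hodge} to the pairs $\{H_0,H_1\}$ and $\{H_{n+1},H_{n+2}\}$, with $\Omega=H_0^{k-s-1-i}H_1^iH_{n+1}^{s-1-j}H_{n+2}^j$. The products within the pairs are $O(\lambda_{s\pm1}(f^n))$, so
$$\frac{\Phi(i,j)\Phi(i+1,j+1)}{\Phi(i+1,j)\Phi(i,j+1)}=1+O(\theta^n).$$
The product over $i<k-s$ and $j<s$ gives
$$\lambda_s(f^{n+1})^2=\lambda_s(f^n)\lambda_s(f^{n+2})(1+O(\theta^n)).$$
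So $\lambda_s(f^{n+1})/\lambda_s(f^n)$ converges exponentially fast, and $\lambda_s(f^n)\asymp d_s^n$.

The second inequality of (\ref{siu}) with $L=H_j$ gives
$$H_j\cdot H_0^{k-1-l}H_n^l\leq C\lambda_{l+1}(f^j)\lambda_l(f^{n-j})\leq C\theta^{\min(j,n-j)}d_s^n,$$
because $l$ and $l+1$ are not both equal to $s$. We conclude with the first inequality of (\ref{siu}) for $L=H_0+H_n$.
\end{proof}

\begin{proposition}\label{degree}
Let $M:X\dashrightarrow\PGL_{m+1}$ be a rational map. The degrees $\tau^*\mathcal O(1)\cdot H^{k-1}$ of the rational maps $\tau:X\dashrightarrow\P^m$ such that $\tau\circ f=M\tau$ are bounded.
\end{proposition}
\begin{proof}
Let $L=\tau^*\mathcal O(1)$, $L_j=(f^j)^*L$ and $\ell=L\cdot H^{k-1}/H^k$. Put
$$w(a,b):=H_{2n}^aH_n^{k-a-b}H_0^b,\qquad \rho(a,b):=\frac{w(a+1,b)\,w(a,b+1)}{w(a,b)\,w(a+1,b+1)}.$$
We first recover the estimate of these mixed degrees given in \cite{X2}. By Lemma \ref{hodge}, $\rho(a,b)\geq1/4$ for $a+b\leq k-2$. The product of the $\rho(a,b)$ over $a<l$ and $b<k-l$ equals $\lambda_l(f^n)^2/(H^k\lambda_l(f^{2n}))=e^{o(n)}$. Hence every $\rho(a,b)$ is $e^{o(n)}$, and $w(a,b)=e^{o(n)}d_a^nd_{k-b}^n$.

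Now let $r(a,b):=L_n\cdot H_{2n}^aH_n^{k-1-a-b}H_0^b/w(a,b)$, so that $r(0,0)=\ell$. Lemma \ref{hodge} applied to $L_n,H_n,H_{2n},H_0$ gives
$$r(a,b)\leq4\rho(a,b)\max\big(r(a+1,b),r(a,b+1)\big)\qquad(a+b\leq k-2).$$
The invariance of $\tau$ gives $\pm(L_1-L_0)\preceq CH$, with $C$ independent of $\tau$. By (\ref{siu}), we have both $L_n\preceq(k\ell+C_n)H_0$ and $L_n\preceq(k\ell+C_n)H_{2n}$, with $C_n$ independent of $\tau$. For $a+b=k-1$, it follows that
$$r(a,b)\leq(k\ell+C_n)\,e^{o(n)}\min(d_a/d_{a+1},\,d_{a+1}/d_a)^n.$$
Since $d_a\neq d_{a+1}$, we can fix $n$, independently of $\tau$, such that $\ell\leq\ell/2+C_n$.
\end{proof}

\begin{corollary}\label{special}
\begin{enumerate}
\item The map $f$ and its Cartesian powers have no non-constant invariant rational function.
\item Assume that $(X,f)$ is the geometric generic fiber of a family over an integral noetherian scheme. The geometric fibers over a dense open subset are cohomologically hyperbolic. If $f$ has no invariant section $\tau$ with values in a given constructible subset of $X\times\P^m$, then the same holds over a dense open subset. Here $M$ and the subset are assumed to be defined over the base.
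\end{enumerate}
\end{corollary}
\begin{proof}
The powers of a non-constant invariant function have unbounded degree, and the Cartesian powers of $f$ are cohomologically hyperbolic. This gives point 1.

Cohomological hyperbolicity in point 2 follows from semi-continuity. Once $n$ is fixed, the proof of Proposition \ref{degree} involves only the degree of $M$ and finitely many intersection numbers. These are constant over a dense open subset of the base. There, the graphs of the invariant sections have bounded degree by (\ref{siu}), so they are parametrized by a constructible subset of a scheme of finite type. Its image in the base misses the generic point, and we conclude by Chevalley's theorem.
\end{proof}

This applies to subbundles, through the Pl\"ucker embedding, and to connections, which are sections of affine bundles.

\section{Almost periodic orbits are abundant}\label{count}

In this section and the next one, $K$ is countable and $f$ is separable. The integer $n$ is a multiple of $4$.

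Let $x$ be the generic point of $X$. Consider the divisors $E_n:=E(x_0,x_n)$ and $\Lambda_n:=2H_0+2H_n-E_n$, and note that $H_0+H_n-E_n$ is free. To a prime component $Z$ of $E_n$ on a model, we attach the valuation $v$ proportional to $\mathrm{ord}_Z$ such that $E_n(v)=1$, and the \emph{weight}
$$m(v):=E_n(\mathrm{ord}_Z)\,(\Lambda_n^{k-1}\cdot Z)\geq0.$$
Only finitely many weights are non-zero. A simple fixed point of $f^n$ gives one valuation of weight $1$.

\begin{proposition}\label{many}
There is $c_0>0$ with the following property. For every $U$, every $T$ and every large enough $n$, the valuations such that $(h_0+\dots+h_n)(v)<1/T$ have total weight at least $c_0d_s^n$.
\end{proposition}
\begin{proof}
We may assume that $T$ is an integer larger than the constant of (\ref{lip}). We cut the orbit into two arcs of length $a=n/2$, and show that the two gluing conditions are asymptotically independent. On $X\times X$, with generic point $(x,y)$, let
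$$L:=H(x_a)+H(y_0),\qquad E:=E(x_a,y_0),\qquad \Lambda:=2L-E,$$
$$B:=\sum_{a/2\leq j\leq a}h(x_j)+\sum_{0\leq j\leq a/2}h(y_j),\qquad D:=(E-TB)_+.$$
Let $L',E',\Lambda',B',D'$ be obtained by exchanging $x$ and $y$. Let $q$ be the intersection form given by $\Lambda^{k-1}\Lambda'^{k-1}$.

By Lemma \ref{growth}, we have $L^kL'^k\asymp d_s^n$, and $L^iL'^{2k-i}=o(d_s^n)$ for $i\neq k$. We also have $B\preceq C(L+\theta^{a/2}L')$. Therefore
$$q(B,B)=q(B',B')=o(d_s^n),\qquad q(B,B')=O(d_s^n),\qquad q(L,L')\asymp d_s^n,$$
where the last constants do not depend on $U$ and $T$. The divisor $D$ is the difference of the free divisors $\max(L-E+TB,L)$ and $L-E+TB$, which are at most $(T+1)B$. So Lemma \ref{hodge} gives
\begin{equation}\label{indep}
q(D,D')=\frac{q(D,L')\,q(L,D')}{q(L,L')}+o(d_s^n).
\end{equation}

Let $\Gamma\simeq X$ be the graph $\{y=x_a\}$. Let $F$ be $L'$, or one of the two free divisors whose difference is $D'$. We claim that
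\begin{equation}\label{restrict}
q(D,F)=(F\cdot\Lambda'^{k-1})_{|\Gamma}+o(d_s^n).
\end{equation}
Let $\widetilde D:=(E-TB-E'-C'B')_+$, where $C'$ is a large constant. We have $0\leq D-\widetilde D\leq E'+C'B'\preceq(C'+1)B'$, so we can replace $D$ with $\widetilde D$.

Let $Z$ be a component of $\widetilde D$ and $v=\mathrm{ord}_Z$. Each of $F$ and $\Lambda'$ is defined by a set of polynomials in the points occurring in $B'$, of bounded degree in each point. The minimum of their valuations is at most $E'(v)$. By (\ref{lip}), replacing $y$ with $x_a$ changes these polynomials by terms of valuation larger than $E'(v)$. So the restrictions to $Z$ of the maps given by $F$ and $\Lambda'$ factor through the residue field of $v_{|K(x)}$.

If $v$ is not trivial on $K(x)$, this field has transcendence degree less than $k$, and $Z$ contributes nothing. Otherwise $v$ is centered at the generic point of $\Gamma$. Near that point, $\widetilde D=E$ is the exceptional divisor of the blow-up of $\Gamma$, and $\Lambda$ restricts to $\mathcal O(1)$ on its fibers $\P^{k-1}$. This proves (\ref{restrict}).

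On $\Gamma$, the divisors $L',E',\Lambda'$ become $H_0+H_n,E_n,\Lambda_n$. So $q(D,L')=q(L,D')\geq\lambda_s(f^n)-o(d_s^n)$. By (\ref{indep}) and (\ref{restrict}),
$$\Big(E_n-T\sum_{\min(j,n-j)\leq n/4}h_j\Big)_+\cdot\Lambda_n^{k-1}\geq 2c_0d_s^n$$
for $n$ large, with $c_0$ independent of $U$ and $T$. By Lemma \ref{growth}, the sum of the other $h_j$ has degree $o(d_s^n)$ against $\Lambda_n^{k-1}$. Hence
$$\sum_vm(v)\big(1-T(h_0+\dots+h_n)(v)\big)_+\geq c_0d_s^n.\qedhere$$
\end{proof}

Since $K$ is countable, a diagonal argument gives finite sets $\V_n$ of such valuations, of total weight at least $c_0d_s^n$ for $n$ large, such that
\begin{equation}\label{good}
\max_{v\in\V_n}\,(h_0+\dots+h_{n+l})(v)\longrightarrow0\qquad\text{for every $U$ and every $l$.}
\end{equation}
The case $l>0$ follows from the case $l=0$ by shrinking $U$. We fix these sets.

\begin{lemma}\label{closing}
Let $t:U\to\Aa^k$ be \'etale, and let $Df^n$ denote the Jacobian matrix in the coordinates $t$. Let $n$ be large and let $v\in\V_n$ satisfy $v(\det(1-Df^n))\leq1/3$. Then $v$ is centered at a simple fixed point $o\in X(K)$ of $f^n$ whose orbit lies in $U$, and $v(\mathfrak m_o)=1$.
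\end{lemma}
\begin{proof}
We work over the completion of $K(X)$ at $v$. Let $\beta=(h_0+\dots+h_n)(v)=o(1)$. On the ball $E(x,\cdot)>C\beta$, the map $t$ is a chart. By (\ref{lip}), $\Phi:=t\circ f^n-t$ is analytic on this ball, and its Taylor coefficients of order $i$ have valuation at least $-Ci\beta$. Moreover $v(\Phi(x))\geq1-o(1)$, and the entries of $D\Phi(x)^{-1}$ have valuation at least $-1/3-o(1)$.

Newton's method gives a simple zero $o$ of $\Phi$ with $E(x,o)>1/2$. By (\ref{lip}), the orbit of $o$ lies in $U$ and $f^n(o)$ lies in the ball. So $o$ is a simple fixed point of $f^n$. As it is isolated, it is defined over $K$, and it is the center of $v$. Near $o$, the divisor $E_n$ is defined by $\mathfrak m_o$.
\end{proof}

\section{Monodromies are generic}\label{density}

Let $G$ be a connected linear algebraic group, embedded in some $\SL_m$. A \emph{cocycle} is a rational map $M:X\dashrightarrow G$. We put $M_n(x):=M(x_{n-1})\cdots M(x_0)$ and $F(x,g):=(f(x),M(x)g)$.

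\step{The Galois group.}
We recall the difference Galois group (see \cite{PS}) in the form that we need. The group $G$ acts by right translations on the field $I$ of $F$-invariant rational functions on $X\times G$. By Corollary \ref{special}, $I^G=K$. By the theorems of Weil and Rosenlicht, $I$ is the function field of a homogeneous space $O$. The \emph{Galois group} $\Gal$ is the reduced stabilizer of a point of $O$.

Let $Z$ be a $G$-variety. An \emph{invariant section} of $Z$ is a point $u$ of $Z$ over the perfect closure of $K(X)$ such that $u\circ f=Mu$. For such a section, $(x,g)\mapsto g^{-1}u(x)$ is $F$-invariant. So, up to a purely inseparable morphism, it is an equivariant map on $O$, and conversely. Thus
\begin{equation}\label{fixed}
\text{the invariant sections of $Z$ correspond to the fixed points of $\Gal$ in $Z$.}
\end{equation}

\step{Statement of the theorem.}
Let $j\geq0$. Let $S\subset U\times G$ be closed, and fix finitely many generators $\varphi$ of its ideal. We say that $S$ is \emph{negligible at level $j$} if, for every $\varepsilon>0$, the $v\in\V_n$ such that
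\begin{equation}\label{near}
\min_\varphi v\big(\varphi(x_{n-j},M_n(x))\big)\geq\varepsilon
\end{equation}
have total weight $o(d_s^n)$. By (\ref{good}), this does not depend on the generators and is not affected by shrinking $U$. In particular, a set which does not dominate $X$ is negligible. Finite unions of negligible sets are negligible. A closed set $\Sigma\subset G$ is \emph{negligible} if $U\times\Sigma$ is.

\begin{theorem}\label{cheb}
Let $N$ be a connected closed normal subgroup of $G$ contained in the derived group of $\Gal$. Let $\Sigma'\subset\Sigma$ be closed subsets of $G$. Assume that $\Sigma'$ is negligible, and that every coset of $N$ contained in $\Sigma$ lies in $\Sigma'$. Then $\Sigma$ is negligible.
\end{theorem}

\step{Graphs of iterates satisfy few equations.}
We fix an open set $U_0$ on which $M$ is regular. Degrees refer to a fixed affine embedding of $U_0\times U_0\times G$.

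\begin{lemma}\label{window}
For every $\Delta$ there is $b\geq0$ such that:
\begin{enumerate}
\item no non-zero function of degree at most $\Delta$ on $U_0\times U_0$ vanishes at $(x_b,x)$;
\item a function of degree at most $\Delta$ on $U_0\times U_0\times G$ which vanishes at $(x_b,x,M_b(x))$ also vanishes at $(x_b,x,M_b(x)\nu)$, for all $\nu\in N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that the Galois group $\Gal_r\subset G^r$ of the product cocycle on $X^r$ contains $N^r$. By (\ref{fixed}), the invariant sections of $G^r/\Gal_r$ are the sections $u\gamma$, where $u$ is one of them and $\gamma$ normalizes $\Gal_r$. Letting $(f,M)$ act on the first factor only transforms $u$ into another invariant section $u\gamma$. Let $\Gal'$ be the closed subgroup generated by $\Gal_r$ and $\gamma$. The image of $u$ in $G^r/\Gal'$ is invariant under the action on the first factor. Fixing general values of the other coordinates and using (\ref{fixed}), we see that a conjugate of $\Gal\times\{1\}$ lies in $\Gal'$. Since $\Gal'/\Gal_r$ is abelian, $N\times\{1\}\subset\Gal_r$. The same holds for each factor.

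Next, let $Y=X\times G$. We claim that an element $Q$ of $K(Y)\otimes_KK(Y)$ which vanishes on the graphs of all the $F^b$ is zero in $K(Y)\otimes_IK(Y)$. Write its image as $\sum a_i\otimes\varphi_i$, with the $\varphi_i$ independent over $I$. Let $V$ be the $K(Y)$-span of the vectors $(\varphi_i\circ F^b)_i$, $b\geq0$. As $F^*$ preserves ranks, $F^*V$ spans $V$. So the reduced echelon basis of $V$ has its entries in $I$. By the independence of the $\varphi_i$, the space $V$ is the whole space. Hence the $a_i$ vanish, which proves the claim.

We apply the claim to the product cocycle. Its invariant functions are fixed by $N^r$. We obtain that a function on $(U_0\times U_0\times G)^r$ which vanishes on the $r$-th power of $\{(x_b,x,M_b(x))\}$ for every $b$ also vanishes on the translates of these sets by $N^r$. When $G$ is trivial, we obtain that the function is zero.

Point 1 means that a certain interpolation determinant $Q_0\neq0$ on a power of $U_0\times U_0$ does not vanish on the corresponding power of $\{(x_b,x)\}$. So it holds for some $b$. Among these $b$, choose one which maximizes the dimension $r_1$ of the space of restrictions to $\{(x_b,x,M_b(x))\}$ of functions of degree at most $\Delta$. Let $Q_1$ be any interpolation determinant of size $r_1+1$ for these functions. The product $Q_0Q_1$, in separate variables, vanishes for every $b$, hence also on the translates. For the chosen $b$, the space of restrictions to $\{(x_b,x,M_b(x)\nu)\}$ therefore has dimension $r_1$ as well. This is point 2.
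\end{proof}

\step{A minimal subvariety.}
We now prove Theorem \ref{cheb}. Assume that $\Sigma$ is not negligible. Choose $j$ and an irreducible $S\subset U_0\times\Sigma$ which is not negligible at level $j$. We take $\dim S$ minimal, and then the degree of its geometric generic fiber over $X$ minimal. If $S$ is $N$-invariant, then $S\subset U_0\times\Sigma'$, which is impossible. So $\dim SN>\dim S$.

Fix a rational number $0<\varepsilon<1/2$ and $c_1>0$ such that, for infinitely many $n$, the valuations satisfying (\ref{near}) with $2\varepsilon$ have weight at least $2c_1d_s^n$.

For $b\geq j$, consider the pull-back of $S$ by $f^{b-j}\times\mathrm{id}$. Over a small open set it is reduced, since $f$ is separable. One of its components is not negligible at level $b$. By minimality, this is the only component which dominates $X$, and its proper closed subsets are negligible at level $b$. We call it $S_b$, and we let
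$$\Xi_b:=\overline{\{(x_b,\,x,\,M_b(x)^{-1}g):\ (x,g)\in S_b\}}\subset U_0\times U_0\times G.$$
The equations of $S_b$ and the pull-backs of linear functions have bounded degree in $g$, and their coefficients have poles bounded by $C(h_0+\dots+h_b)$. By B\'ezout's theorem and Lemma \ref{growth}, $\deg\Xi_b\leq Cd_s^b$.

We use the following theorem of Chardin and Philippon \cite{CP}; see \cite[Theorem 5.5]{W1}, and \cite[Section 2]{W2} for arbitrary fields. \emph{An irreducible affine variety $\Xi$ of codimension $e$ is a component of the zero set of $e$ polynomials, the product of whose degrees is at most $C\deg\Xi$, where $C$ depends only on the ambient dimension.} Let $P_1,\dots,P_e$ be such polynomials for $\Xi_b$, with degrees $\delta_1\leq\dots\leq\delta_e$.

\begin{lemma}\label{gain}
For every $\Delta$ there is $b\geq j$ such that $\delta_{e-k+1}\cdots\delta_e\leq Cd_s^b/\Delta$, with $C$ independent of $\Delta$.
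\end{lemma}
\begin{proof}
Let $b-j$ be given by Lemma \ref{window} for a degree $\Delta'$ which is large in terms of $\Delta$. Let $P$ be a polynomial of degree at most $\Delta$ vanishing on $\Xi_b$. Consider
$$P\big(f^j(x'),\,x,\,g'^{-1}M_j(x')^{-1}g\big)$$
as a function of $g$ in the generic fiber $S_{x'}$ of $S$, and expand it in a basis of the coordinate ring of $S_{x'}$ over $K(x')$. After multiplication by a fixed denominator, the coefficients are functions of $(x',x,g')$ of degree bounded in terms of $\Delta$. They vanish at $(x_{b-j},x,M_{b-j}(x))$. By Lemma \ref{window}, and because $N$ is normal, $P$ vanishes on $\Xi_bN$.

Let $Z$ be a component containing $\Xi_bN$ of the common zero set, in $U_0\times U_0\times G$, of those $P_i$ whose degree is at most $\Delta$. The degree of $Z$ is bounded in terms of $\Delta$. So, outside a hypersurface of $U_0\times U_0$ of bounded degree, the fibers of $Z$ are empty or have dimension $\dim Z-2k$. By Lemma \ref{window}, this hypersurface does not contain $(x_b,x)$. Therefore
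$$\dim Z\geq 2k+(\dim\Xi_bN-k)>\dim\Xi_b+k.$$
Since $\Xi_b$ is a component of the zero set of all the $P_i$, more than $k$ of them have degree larger than $\Delta$. So $\delta_{e-k}>\Delta$, and the lemma follows.
\end{proof}

\step{The comparison principle.}
Fix $\Delta$ and $b$ as in Lemma \ref{gain}, and let
$$\iota(x):=(x,\ x_{n-b},\ M_{n-b}(x)).$$
This map is birational onto its image, whose degree is at most $Cd_s^{n-b}$ with $C$ independent of $b$. For our valuations, $\iota(x)$ is close to $\Xi_b$. We are going to bound their weight by a B\'ezout number.

Let $\gamma$ be a polynomial which vanishes on the other components of $\{P_1=\dots=P_e=0\}$ but not on $\Xi_b$. Put $P(v):=\min_iv(P_i\circ\iota)$. The parametrization of $\Xi_b$ sends $(x_{n-b},M_n(x))$ to $(x_n,x_{n-b},M_{n-b}(x))$. For $v\in\V_n$, this point differs from $\iota(x)$ by terms of valuation at least $1-o(1)$. Recall also that the zero set of $\gamma$ in $S_b$ is negligible. So, for any $T_1\geq1$ and infinitely many $n$, there is $\mathcal W_n\subset\V_n$ of weight at least $c_1d_s^n$ on which
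\begin{equation}\label{W}
P(v)\geq\varepsilon,\qquad v(\gamma\circ\iota)\leq\varepsilon/(4T_1).
\end{equation}

Choose $U\subset U_0$ such that $M_b$ is regular on $U$ and $f^b(U)\subset U_0$. From now on $h$ refers to $U$. By Lemma \ref{growth}, there is $l$ such that $h_0+h_{2l}-3h_l$ is big. So some rational multiple $\Psi_0$ of a principal divisor satisfies $\Psi_0\geq3h_l-h_0-h_{2l}$. Let
$$\Psi:=\sum_{0\leq i<n}(f^i)^*\Psi_0,\qquad\beta:=h_0+\dots+h_{n+2l}.$$
Fix an integer $C_0$ larger than the constant of (\ref{lip}). If $E_n(v)\geq C_0\beta(v)$, then $h_{n+i}(v)=h_i(v)$ for $i\leq2l$. Summing around the cycle, we get for $n>2l$
\begin{equation}\label{barrier}
E_n(v)\geq C_0\beta(v)\ \Longrightarrow\ \Psi(v)\geq\beta(v)/2.
\end{equation}

On $U_0\times U\times G$, with coordinates $(x',x,g)$, the functions $\gamma\cdot(z_i(x')-z_i(x_b))$ vanish on the common zeros of $P_1,\dots,P_e$. By the Nullstellensatz, there are $T_1$ and $C$, independent of $n$, such that for every valuation
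$$P(v)\leq T_1\big(v(\gamma\circ\iota)+E_n(v)\big)+C\beta(v).$$
We use this $T_1$ in (\ref{W}). In particular $\gamma\circ\iota\neq0$, and $-P$ is a free divisor. Let
$$\Theta:=T_1\,\mathrm{div}(\gamma\circ\iota)+T_2\Psi-\frac\varepsilon2\Lambda_n.$$
The divisor $-\Theta$ is free and numerically equivalent to $\frac\varepsilon2\Lambda_n$. We have $v(\gamma\circ\iota)\geq-C\beta(v)$. So if $T_2$ is large, independently of $n$, then (\ref{barrier}) gives:
\begin{itemize}
\item[(a)] $\Theta(v)\geq P(v)$ when $E_n(v)=C_0\beta(v)$;
\item[(b)] $\Theta(v)\geq\frac\varepsilon2E_n(v)$ when $E_n(v)\geq C_0\beta(v)$.
\end{itemize}
By (\ref{good}), $\Psi$ and $\beta$ tend to $0$ on $\V_n$. With (\ref{W}), this gives for $n$ large:
\begin{itemize}
\item[(c)] $\Theta(v)<P(v)$ and $E_n(v)>C_0\beta(v)$ for $v\in\mathcal W_n$.
\end{itemize}

Take a model on which all these divisors are defined, on which $(P-\Theta)_\pm$ have disjoint supports, and on which $(E_n-C_0\beta)_\pm$ have disjoint supports. By (a), we can write $(P-\Theta)_+=R+R'$, where $R$ is supported in $(E_n-C_0\beta)_+$ and $R'$ in $(E_n-C_0\beta)_-$. Put
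$$D:=\max(-P,0),\qquad D':=-P+R.$$
The divisor $D'$ is nef. Indeed, on a curve not contained in the support of $R$, its degree is at least that of $-P$. On a curve contained in this support, its degree is that of the free divisor $D'+R'=\max(-P,-\Theta)$.

We have $D'=-\Theta$ near the support of $R$. By (b), the divisor $D-D'$ is effective, and it is at least $\frac\varepsilon2E_n$ along the components of $R$. By (c), these include the valuations of $\mathcal W_n$ of non-zero weight. Hence
$$D^k\geq D\cdot D'^{k-1}\geq(D-D')\cdot D'^{k-1}\geq(\varepsilon/2)^k\sum_{v\in\mathcal W_n}m(v)\geq(\varepsilon/2)^kc_1d_s^n.$$

On the other hand, $D^k$ counts the solutions, on the image of $\iota$, of $k$ general affine combinations of the $P_i$. By Gaussian elimination, these equations can be taken of degrees at most $\delta_e,\dots,\delta_{e-k+1}$. By B\'ezout's theorem and Lemma \ref{gain}, $D^k\leq Cd_s^n/\Delta$. The constants $C$, $\varepsilon$ and $c_1$ do not depend on $\Delta$. For $\Delta$ large this is a contradiction, and Theorem \ref{cheb} is proved. \hfill$\Box$

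\section{Multipliers modulo $p^2$}\label{witt}

From now on $K$ has characteristic zero. In this section and the next one, $f$ is structure-free.

\step{Choice of the prime.}
Choose \'etale coordinates $t$ on an open set $U$ on which $f$ is \'etale. The right-invariant rational $1$-forms on the bundle $X\times\PGL_k$ of projective frames form a $K(X)$-vector space $\mathcal A$, on which $f$ acts. There is an exact sequence
$$0\to\Omega^1_X\to\mathcal A\to\End_0(TX)^*\to0.$$
Both ends are irreducible, since an invariant distribution gives an invariant subbundle of $\End_0(TX)$. An invariant splitting would be an invariant connection on $\P(TX)$, and its unique lift to $TX$ with trace-free torsion would be an invariant affine connection. So the only invariant subspaces of $\mathcal A$ are $0$, $\Omega_X^1$ and $\mathcal A$.

All our data are defined over a finitely generated subring $R\subset K$, which we can take smooth over $\Zz$. Let $\kappa=\overline{\Ff}_p$ and $W=W(\kappa)$. By Corollary \ref{special}, there are a prime $p$, large with respect to $k$, and a morphism $R\to\kappa$ with the following properties. The reduction $\bar f$ is a separable and cohomologically hyperbolic map of a variety $\bar X$. It has no invariant subspace of $\mathcal A$ other than the three above. If $f$ preserves no connection on the canonical bundle, neither does $\bar f$.

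We lift this morphism to an embedding $R\subset W$, by giving algebraically independent values to \'etale coordinates of $\mathrm{Spec}\,R$.

\begin{lemma}\label{pgl}
The Galois group of any cocycle over $\bar f$ which lifts the projectivized derivative maps onto $\PGL_k$.
\end{lemma}
\begin{proof}
Otherwise (\ref{fixed}) gives a non-constant invariant function on $\bar X\times\PGL_k$. Taking $p$-th roots, we can assume that its differential is not zero. The span of the differentials of all invariant functions is stable under right translations. So it comes from a non-zero invariant subspace of $\mathcal A$.

If this subspace is $\mathcal A$, the function field is finite over the field of invariants. Then $\bar f$ has finite order, which is absurd. If it is $\Omega^1_{\bar X}$, all invariant functions are killed by the derivations along $\PGL_k$. Choose invariant functions $u_1,\dots,u_k$ such that the matrix $c=(\partial u_i/\partial t_j)$ is invertible. The map $(x,g)\mapsto c(x,g)g\in\PGL_k$ is invariant. So these derivations kill both $c$ and $cg$, hence $g$, which is absurd.
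\end{proof}

\step{The cocycle.}
The residue disc of a point $x\in U(\kappa)$ has the coordinate $z=t-[t(x)]$, where brackets denote Teichm\"uller lifts. In these coordinates, and modulo the ideal $(p^2,pz^2,z^3)$, the map $f$ reads
$$z\mapsto p\beta+Az+Q(z).$$
Here $\beta\in\kappa^k$, $A\in\GL_k(W/p^2)$, and $Q$ is a quadratic map over $\kappa$. Under composition these maps form a group $G$. In Witt coordinates, $G$ is a connected linear algebraic group over $\kappa$, and we obtain a cocycle $M:\bar X\dashrightarrow G$ (see \cite{Gre}). We write $\bar A$ for $A$ modulo $p$, and identify $\mathfrak{gl}_k$ with the normal subgroup of the maps $z\mapsto(1+pB)z$.

\begin{lemma}\label{large}
The derived group of the Galois group $\Gal$ of $M$ contains $\mathfrak{sl}_k$. It contains $\mathfrak{gl}_k$ if $f$ preserves no connection on the canonical bundle.
\end{lemma}
\begin{proof}
The first point is proved as a well-known lemma of Serre \cite[IV, 3.4]{Se}. Let $B$ be nilpotent of rank one. By Lemma \ref{pgl}, some $g\in[\Gal,\Gal]$ has $\bar A=1+B$. It acts on $W[z]/(p^2,pz^2,z^3)$ as $1+\nu$, with $\nu$ nilpotent. The length of this ring is less than $p$. So
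$$g^p(z)=z+p\nu(z)+\tbinom p2\nu^2(z)+\dots=z+pBz.$$
The matrices $B$ generate $\mathfrak{sl}_k$ additively, which gives the first point.

For the second point, let $V=\kappa^k$ and let $V^{(q)}$ denote its Frobenius twists. The group $G$ acts on two affine spaces: the space $Z_1=(pW/p^2)^k$, and the space $Z_2$ of values at the origin of connections on the canonical bundle over $\kappa$. An element with $\bar A=1$ acts on $Z_1$ as the translation by $p\beta$. Up to sign, it acts on $Z_2$ as the translation by the linear form $c=\mathrm{div}\,Q$.

We claim that neither space has an invariant section. For $q\geq p$, the representations $V^{(q)}\otimes V^*$ and $V^{*(q)}\otimes V^*$ of $\SL_k$ have no zero weight. By (\ref{fixed}), they have no non-zero invariant section.

Let $y$ be an invariant section of $Z_1$ or $Z_2$. If it is not rational, let $q\geq p$ be minimal such that its coordinates $y_i^q$ are. They satisfy affine equations whose coefficients are $q$-th powers. So $(dy_i^q)_i$ is a non-zero invariant section of one of these representations, which is impossible. A rational invariant section of $Z_2$ is excluded by the choice of $p$.

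It remains to exclude a rational invariant section of $Z_1$, and we do it by dividing the differential of Frobenius by $p$, as in \cite{DI}. Let $f_i=t_i\circ f$, and let $\phi$ be the lift of Frobenius such that $\phi^*t_j=t_j^p$. In Witt coordinates, the invariance reads
$$y_i\circ\bar f=\sum_j(\partial_jf_i)^p\,y_j+\frac{\phi^*f_i-f_i^p}{p}\pmod p.$$
Differentiating, we see that the forms $\omega_i=dy_i+t_i^{p-1}dt_i$ satisfy $\bar f^*\omega_i=\sum_j(\partial_jf_i)^p\omega_j$. They are not zero, since $t_i^{p-1}dt_i$ is not exact. This is a non-zero invariant section of $V^{(p)}\otimes V^*$, and the claim is proved.

So $\Gal$ has no fixed point in $Z_1$ or $Z_2$. It follows that it acts on each of them with a non-zero translation. Indeed, otherwise an element whose linear part is a non-trivial scalar matrix of $\SL_k$ would act centrally, and $\Gal$ would fix its unique fixed point. A group is not the union of two proper subgroups, so some $g\in\Gal$ has $\bar A=1$, $\beta\neq0$ and $c\neq0$.

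Let $g'$ be the conjugate of $g$ by an element of $\Gal$ with linear part $1+B$, where $B$ is nilpotent of rank one. It has $\beta'=(1+B)\beta$ and $c'=c\circ(1-B)$. The commutator of $g$ and $g'$ is $DQ(\beta')-DQ'(\beta)\in\mathfrak{gl}_k$. Its trace is $c(\beta')-c'(\beta)=2c(B\beta)$, which takes every value in $\kappa$ as $B$ varies.
\end{proof}

\step{The case of an invariant connection on the canonical bundle.}
Assume that $f$ preserves such a connection. Its curvature is an invariant $2$-form. If $k\geq3$, this form vanishes, since the stabilizer of the line it spans would be a non-trivial invariant subbundle of $\End_0(TX)$. If $k=2$ and the form is not zero, we use instead the connection for which it is flat. So $f$ preserves a flat connection, which we can assume regular on $U$.

Embed $R$ in $\Cc$, and let $\Gamma_0\subset\Cc^*$ be the monodromy group of this connection on $U(\Cc)$. For the branches $\omega$ of a flat section, the ratios $f^*\omega/\omega$ lie in a single coset of $\Gamma_0$. Hence the determinants $\alpha_1\cdots\alpha_k$ at the simple periodic points with orbit in $U$ lie in a finitely generated group.

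Let $\Lambda$ be the $\Qq_p$-span of the $p$-adic logarithms of those determinants which belong to $W^\times$. It has finite dimension, so the image $\bar\Lambda$ of $\Lambda\cap W$ in $\kappa$ is finite.

\step{Proof of points 1 and 2 in Theorem \ref{main}.}
We prove a more precise statement.

\begin{theorem}\label{logs}
There is a Zariski dense set of periodic points with orbit in $U(W)$ and with the following properties. The multipliers $\alpha_i$ belong to $W^\times$. Modulo $p$, they are distinct and different from $1$. Every $\Qq_p$-linear relation between the $\log\alpha_i$ is a multiple of $\sum_i\log\alpha_i=0$. If $f$ preserves no connection on the canonical bundle, there is no relation at all.
\end{theorem}
\begin{proof}
Let $\Sigma'\subset G$ be the set where $\bar A$ has a multiple eigenvalue or the eigenvalue $1$. Its image in $\GL_k$ contains no coset of $\SL_k$. So it is negligible, by Lemma \ref{pgl} and Theorem \ref{cheb} applied to $D\bar f$ with $N=\SL_k$.

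An element $g\notin\Sigma'$ has a unique fixed point in $(pW/p^2)^k$. Its derivative there is well defined modulo $p^2$, with eigenvalues $[\bar\alpha_i](1+p\ell_i)$. The $\ell_i^p$ are regular functions on a finite cover of $G\setminus\Sigma'$. Multiplying $g$ by $B\in\mathfrak{gl}_k$ adds to $\ell=(\ell_i)$ the diagonal of $B$ in an eigenbasis of $\bar A$.

If there is no invariant connection, let $N=\mathfrak{gl}_k$. Let $\Sigma$ be the union of $\Sigma'$ and of the set where $\chi\cdot\ell=0$ for some non-zero $\chi\in\Ff_p^k$. Otherwise, let $N=\mathfrak{sl}_k$, and use the condition $\chi\cdot\ell\in\bar\Lambda$ for some non-zero $\chi\in\Ff_p^k$ with $\sum\chi_i=0$. Such a $\chi$ is not proportional to $(1,\dots,1)$, since $p\nmid k$. In both cases $\Sigma$ is closed, and every coset of $N$ contained in $\Sigma$ lies in $\Sigma'$. By Lemma \ref{large} and Theorem \ref{cheb}, $\Sigma$ is negligible.

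The sets $\V_n$ have weight at least $c_0d_s^n$. So, by Lemma \ref{closing}, every dense open subset of $\bar X$ contains a periodic orbit whose monodromy lies outside $\Sigma$. By Hensel's lemma it lifts to a periodic orbit over $W$, and $\log\alpha_i\equiv p\ell_i\pmod{p^2}$. The lifts are Zariski dense because their reductions are.

In the first case the $\log\alpha_i$ are independent over $\Qq_p$. In the second case, a relation which is not proportional to $(1,\dots,1)$ gives a primitive $\chi\in\Zz_p^k$ with $\sum\chi_i=0$ and $\sum\chi_i\log\alpha_i\in\Lambda$. Then $\chi\cdot\ell\in\bar\Lambda$, which we have excluded.
\end{proof}

These periodic points are simple. So they are algebraic over the fraction field of $R$, and they give points of $X(K)$. Points 1 and 2 of Theorem \ref{main} follow.

\section{Zariski dense orbits}\label{orbits}

Let $o$ be a point given by Theorem \ref{logs}. We take coordinates $z$ centered at $o$ in which the derivative is diagonal. After rescaling $z$, some iterate $g$ of $f$ is congruent to the identity modulo $p$ on the closed unit polydisc. Then $\xi:=\log g^*$ is an analytic vector field with flow $g$ at time $1$ (see \cite{Poo}). Its linear part is $S=\sum a_iz_i\partial_i$, where $a$ is proportional to $(\log\alpha_i)$.

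There are two cases. In the \emph{free case}, the $a_i$ are independent over $\Qq_p$. In the \emph{isochoric case}, their only relation is $\sum a_i=0$. Then $\det Dg(o)=1$ and $f$ preserves a flat connection on the canonical bundle, so $\xi$ preserves a formal volume form.

The free case is essentially treated in \cite{ABR}. In the isochoric case, the next lemma is a $p$-adic analogue of a theorem of Vey \cite{Vey}, and we prove it by Bruno's iteration. We put $u=z_1\cdots z_k$.

\begin{lemma}\label{normal}
In suitable analytic coordinates at $o$, we have $\xi=\sum a_i(u)z_i\partial_i$. The functions $a_i(u)$ are constant in the free case, and have sum zero in the isochoric case.
\end{lemma}
\begin{proof}
The field $z^\mu\partial_i$ has degree $|\mu|-1$ and weight $\mu-e_i$. Weights are taken in $\Zz^k$ in the free case, and in $\Zz^k/\Zz(1,\dots,1)$ in the isochoric case. For $Y=\sum Y_{\mu,i}z^\mu\partial_i$, let $\|Y\|_r=\max|Y_{\mu,i}|r^{|\mu|-1}$. We normalize $\xi$ so that $\|S\|_r=1$. All norms on a finite-dimensional $\Qq_p$-space are equivalent, so there is $c\leq 1$ with $|\chi\cdot a|\geq c|\chi|_p$ for all weights $\chi$.

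In the free case, the fields of weight zero are linear. In the isochoric case, any formal normal form of $\xi$ is of the form $\sum a_i(u)z_i\partial_i$. It preserves a formal volume form $w\,dz$, and so does its semisimple part $S$. Hence $w$ is a function of $u$, and the invariance reads $\frac{d}{du}\big(uw\sum a_i(u)\big)=0$. So $\sum a_i(u)=0$. The same holds for the terms of a partial normal form, since it can be completed to a formal one.

Assume that $\xi=\xi_0+\xi_1$, where $\xi_0$ has weight zero and degrees less than $m$, and $\xi_1$ has degrees at least $m$. Assume also that $\|\xi-S\|_r<c$. This holds for $m=1$ and $r$ small. If $Y$ has weight $\chi\neq0$, then
$$[\xi_0,Y]=(\chi\cdot a(u))\,Y-Y(u)\sum a_i'(u)z_i\partial_i.$$
The function $\chi\cdot a(u)$ is invertible, and its inverse has norm $|\chi\cdot a|^{-1}$. The second term is an operator of norm at most $1$ and of square zero, which commutes with functions of $u$.

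We can thus find $Y$, with degrees at least $m$ and $\|Y\|_r\leq Cm^2$, such that $[\xi_0,Y]$ is the part of $\xi_1$ of non-zero weight and of degree less than $2m$. For $r'=r(C'm^2)^{-1/m}$ we have $\|Y\|_{r'}\leq c|p|$. So $\exp Y$ is an automorphism of the polydisc of radius $r'$. It transforms $\xi$ into a field which satisfies our assumptions for $2m$ and $r'$.

Along $m=1,2,4,\dots$, the radii have a positive limit. The changes of coordinates converge on every smaller polydisc.
\end{proof}

\noindent\emph{Proof of point 3 in Theorem \ref{main}.}
The points which are algebraic over the fraction field of $R$ are dense in $U(W)$. Take such a point $x$ close to $o$, with all its coordinates $z_i(x)$ non-zero. Its orbit under $f$ is well defined. Let $\varphi\in W[U]$ vanish on its orbit under $g$. Let $\varphi_\chi$ be the value at $x$ of the part of $\varphi$ of weight $\chi$, and let $b_\chi=\exp(\chi\cdot a(u(x)))$. Then
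$$\sum_\chi\varphi_\chi\,b_\chi^{\,j}=0\qquad\text{for all }j\geq0.$$
The $\varphi_\chi$ tend to $0$, and the $b_\chi$ are distinct elements of a compact set. Polynomials are dense in the continuous functions on this set, by Kaplansky's theorem. Testing against indicator functions of small balls, we get $\varphi_\chi=0$ for all $\chi$.

In the free case, it follows that $\varphi=0$, so the orbit of $x$ is Zariski dense. This covers the maps of point 2.

In the isochoric case, the Zariski closure of the orbit contains the germ at $x$ of the hypersurface $\{u=u(x)\}$. If the orbit is not dense, then $x$ lies on a periodic hypersurface. If this happens for all our points $x$, there are infinitely many periodic hypersurfaces. By a theorem of Cantat \cite{Can}, a birational map with infinitely many periodic hypersurfaces has a non-constant invariant rational function. This contradicts Corollary \ref{special}. \hfill$\Box$

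\section{Generic twists are structure-free}

We prove Theorem \ref{twist}. Let $F$ be a homogeneous lift of $f$, of degree $\delta\geq2$. Let $A$ be the generic point of $\GL_{k+1}$, and let $g=f\circ A$, over an algebraic closure of $K(A)$. By \cite[Theorem 1, point 1]{Vi}, we have $d_l(g)=\lambda_l(f)$ for all $l$, so $g$ is cohomologically hyperbolic. By Corollary \ref{special}, it is enough to prove the theorem for $g$.

\step{Fixed points.}
By Kleiman's transversality theorem, $g$ has $\sum_l\lambda_l(f)\geq k+2$ fixed points, and it is \'etale at each of them. We lift them to \emph{fixed vectors} $o$, such that $F(Ao)=o$, and we put $w=Ao$.

The pairs $(A,o)$ form an irreducible variety. When $w$ is fixed and $A$ varies, $Dg(o)$ describes $\GL_k$, with irreducible fibers. So the multipliers $\alpha_i$ at $o$ are algebraically independent, and their Galois group over $K(A,o)$ is the full symmetric group.

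The tuples $(A,o_0,\dots,o_k)$, where the $o_i$ form a basis of fixed vectors, are parametrized by an open set of tuples $(w_0,\dots,w_k)$. Rescaling $w_i$ multiplies $Dg(o_i)$ by an arbitrary scalar. So these fixed points are simple in general, and the projection to $A$ is generically finite, hence dominant. Therefore $g$ has a basis of fixed vectors, the corresponding $w_i$ are independent generic vectors over $K$, and the Galois group of $K(A)$ is transitive on such ordered bases.

\step{Invariant tensors.}
Let $\mathcal E$ be the bundle on $\P^k$ associated with the tangent bundle and a representation of $\GL_k$.

\begin{lemma}\label{tensor}
Let $T\neq0$ be a section of $\mathcal E\otimes\mathcal O(m)$ defined over $K(A)$. Assume that $g^*T=c\,(J\circ A)\,T$, where $c\in K(A)^*$ and $J$ is a product of integer powers of factors of $\Jac F$. Then $T$ is invariant under $\SL_{k+1}$.
\end{lemma}
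\begin{proof}
The leading Taylor term of $T$ at $o$ is an eigenvector of $Dg(o)^*$. So $cJ(w)=\prod\alpha_i^{\chi_i}$, where $\chi$ is its weight. The left-hand side belongs to $K(A,o)$. Hence $\chi=(e,\dots,e)$, and $e$ does not depend on $o$.

We have $\det Dg(o)=\delta^{-1}\det A\cdot\Jac F(w)$. So $J/(\Jac F)^e$ takes the same value at $w_0$ and $w_1$, and it is constant. Comparing degrees gives $m=e(k+1)$. Thus $T$ is a section of $\mathcal E\otimes K_{\P^k}^{-e}$. As such, its leading term at each fixed point has weight zero.

In other words, $T$ has only non-negative weights for any group of homotheties centered at a fixed point. A basis of fixed vectors defines $k+1$ such one-parameter groups, whose product is trivial in $\PGL_{k+1}$. So $T$ is invariant under the diagonal torus of this basis.

Since there are at least $k+2$ fixed points, another basis gives another torus. The Lie algebra of the stabilizer of $T$ therefore contains a root vector. By transitivity on ordered bases, it contains all of them.
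\end{proof}

An invariant subbundle of $\End_0(T\P^k)$ gives an invariant line in an exterior power. The product of its Galois conjugates is an invariant line in a symmetric power, defined over $K(A)$. A generator $T$ without zeros in codimension one satisfies the hypothesis of Lemma \ref{tensor}, since $g$ is \'etale outside $\{\Jac F\circ A=0\}$. So the product is homogeneous, and so is each factor because $\SL_{k+1}$ is connected. The only homogeneous subbundles of $\End_0(T\P^k)$ are the two trivial ones.

An invariant affine connection induces an invariant connection on the canonical bundle. If there is an invariant connection on this bundle, averaging gives one defined over $K(A)$. It has poles, since the canonical bundle has non-zero degree. A reduced equation $T$ of its polar set satisfies the hypothesis of Lemma \ref{tensor}. But no hypersurface is invariant under $\SL_{k+1}$. This proves Theorem \ref{twist}. \hfill$\Box$

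\medskip
\noindent{\bf Question.} For a symplectic map in dimension $k\geq4$, the multipliers satisfy $k/2$ relations. The method of Section \ref{orbits} can then give at best orbit closures of dimension $k/2$. Do cohomologically hyperbolic symplectic maps always have a Zariski dense orbit over $\overline{\Qq}$?

\begin{thebibliography}{ABR}
\bibitem[ABR]{ABR} E. Amerik, F. Bogomolov and M. Rovinsky, Remarks on endomorphisms and rational points, \emph{Compos. Math.} 147 (2011).
\bibitem[AC]{AC} E. Amerik and F. Campana, Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial, \emph{Pure Appl. Math. Q.} 4 (2008).
\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, \emph{Acta Math.} 149 (1982).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, Degree growth of meromorphic surface maps, \emph{Duke Math. J.} 141 (2008).
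\bibitem[Bu]{Bui} A. Buium, Geometry of $p$-jets, \emph{Duke Math. J.} 82 (1996).
\bibitem[Ca]{Can} S. Cantat, Invariant hypersurfaces of endomorphisms of compact complex manifolds, \emph{Math. Res. Lett.} 17 (2010).
\bibitem[CP]{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation, \emph{J. Algebraic Geom.} 8 (1999).
\bibitem[Da]{Dang} N.-B. Dang, Degrees of iterates of rational maps on normal projective varieties, \emph{Proc. Lond. Math. Soc.} 121 (2020).
\bibitem[DI]{DI} P. Deligne and L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, \emph{Invent. Math.} 89 (1987).
\bibitem[Fa]{Fak} N. Fakhruddin, Questions on self maps of algebraic varieties, \emph{J. Ramanujan Math. Soc.} 18 (2003).
\bibitem[Gr]{Gre} M. J. Greenberg, Schemata over local rings, \emph{Ann. of Math.} 73 (1961).
\bibitem[Gu]{Gu} V. Guedj, Propri\'et\'es ergodiques des applications rationnelles, arXiv:math/0611302.
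\bibitem[GK]{GK} L. Guth and N. H. Katz, Algebraic methods in discrete analogs of the Kakeya problem, \emph{Adv. Math.} 225 (2010).
\bibitem[Li]{Li} X. Li, Counting periodic points of rational self-maps of projective varieties, arXiv:2611.32875.
\bibitem[LZ]{LZ} M. Luo and Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds, arXiv:2610.28617.
\bibitem[MW]{MW} Y. Matsuzawa and L. Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, arXiv:2212.05804.
\bibitem[MX]{MX} Y. Matsuzawa and J. Xie, Arithmetic degree and its application to Zariski dense orbit conjecture, preprint (2024).
\bibitem[MS]{MS} A. Medvedev and T. Scanlon, Invariant varieties for polynomial dynamical systems, \emph{Ann. of Math.} 179 (2014).
\bibitem[Po]{Poo} B. Poonen, $p$-adic interpolation of iterates, \emph{Bull. Lond. Math. Soc.} 46 (2014).
\bibitem[PR]{PR} G. Prasad and A. Rapinchuk, Existence of irreducible $\mathbb R$-regular elements in Zariski-dense subgroups, \emph{Math. Res. Lett.} 10 (2003).
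\bibitem[PS]{PS} M. van der Put and M. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem[Se]{Se} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.
\bibitem[Ve]{Vey} J. Vey, Alg\`ebres commutatives de champs de vecteurs isochores, \emph{Bull. Soc. Math. France} 107 (1979).
\bibitem[Vi]{Vi} G. Vigny, Hyperbolic measure of maximal entropy for generic rational maps of $\P^k$, arXiv:1112.0501.
\bibitem[W1]{W1} M. Walsh, The polynomial method over varieties, \emph{Invent. Math.} 222 (2020).
\bibitem[W2]{W2} M. Walsh, Concentration estimates for algebraic intersections, arXiv:1906.05843.
\bibitem[X1]{X1} J. Xie, The existence of Zariski dense orbits for endomorphisms of projective surfaces, arXiv:1905.07021.
\bibitem[X2]{X2} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.
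\end{thebibliography}

\end{document}
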